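\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\dbar}{\bar\partial}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{How many points of an algebraic variety\\ fit in a ball?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The real points of a $k$-dimensional variety of degree $D$ in the unit
ball of an arbitrary norm can be covered by $D(C/\eps)^k$ balls of
radius $\eps$, where $C$ is an absolute constant. This holds below an
explicit threshold for $\eps$ that does not depend on the norm, and it
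is sharp. For maps with Newton polytope $\Delta$ it holds at all scales,
with $k!\vol(\Delta)$ in place of $D$. The proof uses H\"ormander's
estimate for the $\dbar$-equation.
\end{abstract}

\section{Introduction}

Let $V\subset\C^n$ be an irreducible algebraic variety of dimension
$k\ge1$. A generic affine subspace $A$ of codimension $k$ meets $V$ in
$D$ points, where $D$ is the degree of $V$. We write $t(V)$ for the least
integer $t$ such that, for generic $A$, every function on $V\cap A$ is
the restriction of a polynomial of degree at most $t$. Lagrange
interpolation gives $t(V)\le D-1$. For a projective complete intersection
of degrees $d_1,d_2,\dots$ one has $t(V)\le\sum(d_j-1)$.

For a subset $K$ of a normed space, let $N(\eps,K)$ be the least number
of closed balls of radius $\eps$, centered in $K$, that cover $K$. Its
logarithm is the metric entropy of $K$. Let $B$ be the unit ball of a
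norm on $\R^n$. If $V$ is a linear subspace, a comparison of volumes
gives
\[
N(\eps,V\cap B)\le(3/\eps)^k,\qquad 0<\eps\le1,
\]
whatever $n$ and the norm may be. The problem considered here is to find
the corresponding bound for nonlinear $V$.

Covering numbers of algebraic sets are classically estimated through the
variations of Vitushkin; see Yomdin and Comte \cite{YC}. These estimates
concern the Euclidean norm and depend on $n$. Zhang and Kileel \cite{ZK}
improved the dependence on $n$, and gave applications to tensors and
neural networks. For the Euclidean norm, Lelong's volume inequality gives
a bound that is free of $n$, with exponent $2k$ in place of $k$. For the
maximum norm the usual tool is Warren's theorem \cite{Wa}. Applied to a
map $\R^k\to\R^n$ of degree $d$, with $n\ge k$, it gives
$(Cdn/k\eps)^k$. The resulting term $k\log(n/k)$ in the entropy is a
familiar loss in counting arguments. We are not aware of a published
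bound for varieties that is independent of both $n$ and the norm.

We prove such a bound. Throughout, $C$ denotes an absolute constant that
may change from line to line.

\begin{theorem}\label{main}
Let $V\subset\C^n$ be irreducible, of dimension $k\ge1$ and degree $D$,
and put $t=t(V)$. Let $B$ be the unit ball of any norm on $\R^n$, and let
$0<\eps\le1$.

(i) We have
\[
N(\eps,V\cap B)\le D\left(\frac C\eps+\frac{Ct}k\right)^k .
\]
In particular, $N(\eps,V\cap B)\le D(C/\eps)^k$ whenever $\eps t\le k$.

(ii) Regardless of $t$, we have $N(\eps,V\cap B)\le D(CL/\eps)^k$, where
$L=\log D+k\log(2k/\eps)$.

(iii) For all $k$ and $D$ there are a variety with $t\le1$ and a norm
such that $N(\eps,V\cap B)\ge D(17\eps)^{-k}$ for $0<\eps\le1/12$.
\end{theorem}

Thus the worst case is determined, up to the value of $C$, for
$\eps t\le k$. This range contains all $\eps\le k/D$. For $\eps t>k$ we
fall short: the best general bound we have is the smaller of (i) and
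(ii), and we do not know whether the term $Ct/k$ can be deleted.

For parametrized sets there is no restriction on the scale. The degree is
then replaced by the normalized volume of the Newton polytope, as in
Kouchnirenko's count of the solutions of a polynomial system \cite{Ko}.

\begin{theorem}\label{newton}
Let $\Delta\subset\R^k$ be a $k$-dimensional lattice polytope containing
$0$, let $E$ be a normed space, and let
\[
P(x)=\sum_{\alpha\in\Delta\cap\Z^k}x^\alpha v_\alpha,\qquad v_\alpha\in E .
\]
Let $K$ be the set of values $P(x)$ of norm at most $1$, and let
$0<\eps\le1$.

(i) If $E$ is real and $x$ ranges over $(\R\setminus\{0\})^k$, then
\[
N(\eps,K)\le k!\vol(\Delta)\,(C/\eps)^k .
\]

(ii) If $E$ is complex and $x$ ranges over $(\C\setminus\{0\})^k$, then
\[
N(\eps,K)\le k!\vol(\Delta)\,(C/\eps)^{2k+2}.
\]
For every sufficiently large integer $s$ there is a map of this kind with
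polytope $s\Delta$ and $N(1/4,K)\ge k!\vol(s\Delta)$.
\end{theorem}

No bound on $x$ or on the coefficients is assumed. The main point of both
theorems is that $C$ does not depend on $k$. For example, this determines
the entrywise entropy of bounded matrices of rank $r$ up to a constant
per degree of freedom (Corollary~\ref{cor}). It also makes
Theorem~\ref{newton}(ii) strong enough to imply the reverse Santal\'o
inequality of Bourgain and Milman \cite{BM}, as we show at the end of the
paper.

Our method is close to Nazarov's proof \cite{Na} of that inequality, and
to B{\l}ocki's lower bound \cite{Bl} for the Bergman kernel in terms of
sublevel sets of a Green function. We combine a bound of this kind with a
trace argument of the type used by Landau \cite{La} for density theorems.

Section 2 bounds the size of a separated set by the dimension of a space
of holomorphic functions. In Section 3 we estimate this dimension for
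varieties and for Newton polytopes, and deduce the upper bounds and their
corollaries. The matching examples are given in Section 4.

\section{Upper Bound Estimate}

We say that points $x_1,\dots,x_M$ are \emph{$\delta$-separated} by
functions $p_1,\dots,p_s$ if
\[
\max_{i,l}|p_l(x_i)|\le1,\qquad
\max_l|p_l(x_i)-p_l(x_j)|\ge\delta\quad(i\ne j).
\]
We always assume $0<\delta\le2$. The aim is to bound $M$ independently
of $s$.

Let $X$ be a connected Stein manifold of dimension $k$ with a nowhere
vanishing holomorphic $k$-form $\Omega$, and let $\lambda$ be the measure
$i^{k^2}\Omega\wedge\overline\Omega$. We use H\"ormander's theorem
\cite{Ho} in the form given by Demailly \cite[Theorem VIII.6.1]{De}.

\medskip\noindent\emph{Let $\varphi$ be smooth and strictly
plurisubharmonic on $X$, and let $\alpha$ be a smooth $\dbar$-closed
$(0,1)$-form. Then there is a function $u$ with $\dbar u=\alpha$ and
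\begin{equation}\label{hor}
\int_X|u|^2e^{-\varphi}\,d\lambda
\le\int_X|\alpha|_\varphi^2\,e^{-\varphi}\,d\lambda,
\end{equation}
provided the right side is finite. Here $|\alpha|_\varphi$ is the length
of $\alpha$ in the metric $i\partial\dbar\varphi$.}

\medskip
We also use the standard fact that a holomorphic function which is
locally square integrable near an analytic hypersurface extends across
it.

\begin{proposition}\label{prop}
Let $\varphi_0$ be smooth and strictly plurisubharmonic on $X$, and
suppose that $\mu=e^{-\varphi_0}\lambda$ is a finite measure. Let
$P=(p_1,\dots,p_s)$ be holomorphic on $X$, and let $\cH$ be the space of
holomorphic $f$ on $X$ with
\[
\int_X|f|^2\Bigl(1+\max_l|p_l|\Bigr)^{-2k-2}d\mu<\infty .
\]
If $x_1,\dots,x_M\in X$ are $\delta$-separated by $p_1,\dots,p_s$, then
\[
M\le98\,e^k\,(10/\delta)^{2k+2}\dim\cH .
\]
\end{proposition}

\begin{proof}
Since $\cH$ contains the constants, we may assume $M\ge2$ and
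$\dim\cH<\infty$. Choose an integer $q$ with $s^{1/(2q)}\le2$, and let
$\|w\|=(\sum_l|w_l|^{2q})^{1/(2q)}$ on $\C^s$. Then $\|P(x_i)\|\le2$, and
the open sets
\[
U_i=\{x\in X:\|P(x)-P(x_i)\|<\delta/2\}
\]
are disjoint. Put
\[
W=\frac{2(2+\|P\|)}\delta,\qquad d\nu=W^{-2k-2}d\mu,
\]
and give $\cH$ the inner product of $L^2(\nu)$. We have $W\ge1$ on $X$
and $W\le10/\delta$ on each $U_i$. We shall find, for each $i$, a nonzero
$f\in\cH$ with
\begin{equation}\label{mass}
\int_{U_i}|f|^2d\nu\ge\frac{(\delta/10)^{2k+2}}{98e^k}\int_X|f|^2d\nu .
\end{equation}
This suffices. Indeed, if $(e_j)$ is an orthonormal basis of $\cH$, every
unit vector $f$ satisfies $|f|^2\le\sum_j|e_j|^2$ pointwise. Hence the
measure $\sum_j|e_j|^2\nu$, of total mass $\dim\cH$, gives each of the
disjoint sets $U_i$ mass at least $(\delta/10)^{2k+2}/(98e^k)$.

Fix $i$. Among the holomorphic functions on $U_i$ with value $1$ at
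$x_i$, let $h$ minimize the $L^2(\mu)$ norm, and put
$\kappa=\int_{U_i}|h|^2d\mu$. The minimizer exists and $0<\kappa<\infty$,
because $\mu$ is finite and evaluation at $x_i$ is continuous on the
Bergman space of $U_i$.

Choose a nonconstant $p_l$ and let $Y=\{p_l=p_l(x_i)\}$. The manifold
$X\setminus Y$ is Stein. On it, the function
\[
\tau=\log\frac{4\|P-P(x_i)\|^2}{\delta^2}
\]
is smooth and plurisubharmonic. We take
\[
\varphi=\varphi_0+k\tau+\psi(\tau),\qquad\psi(y)=\log(1+e^y).
\]
As $\psi$ is increasing and convex, $\varphi$ is strictly
plurisubharmonic and
$i\partial\dbar\varphi\ge\psi''(\tau)\,i\partial\tau\wedge\dbar\tau$.
Therefore $|\dbar\tau|_\varphi^2\le1/\psi''(\tau)$, which is at most $6$
where $-1\le\tau\le0$.

Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-1]$ and to
$0$ on $[-1/4,\infty)$, with $|\chi'|\le2$. The function $\chi(\tau)h$,
extended by zero outside $U_i$, is smooth. The form
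$\alpha=\dbar(\chi(\tau)h)$ vanishes unless $-1\le\tau<0$, and there
\[
|\alpha|_\varphi^2\le24|h|^2,\qquad e^{-\varphi}\le e^ke^{-\varphi_0}.
\]
By (\ref{hor}) on $X\setminus Y$, there is a solution of $\dbar u=\alpha$
with
\begin{equation}\label{u}
\int\frac{|u|^2}{e^{k\tau}(1+e^\tau)}\,d\mu\le24e^k\kappa .
\end{equation}
Now $e^\tau\le W^2$, so the denominator is at most $2W^{2k+2}$. Thus
$f=\chi(\tau)h-u$ is holomorphic on $X\setminus Y$ and
\[
\int|f|^2d\nu\le2\kappa+96e^k\kappa\le98e^k\kappa .
\]
It follows that $f$ extends across $Y$ and belongs to $\cH$.

Near $x_i$, the function $u=h-f$ is holomorphic. In local coordinates
$e^{-k\tau}$ is at least a constant times $|x-x_i|^{-2k}$, which is not
integrable. So (\ref{u}) forces $u(x_i)=0$, that is, $f(x_i)=1$. By the
minimality of $h$,
\[
\int_{U_i}|f|^2d\nu\ge(\delta/10)^{2k+2}\int_{U_i}|f|^2d\mu
\ge(\delta/10)^{2k+2}\kappa .
\]
This proves (\ref{mass}).
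\end{proof}

\section{Entropy of Algebraic Sets}

To apply Proposition~\ref{prop} we need to count the functions in $\cH$.
For a variety we take traces down to $\C^k$. The count is a version of
the Castelnuovo--Harris bound for the genus \cite{Ha}.

\begin{lemma}\label{variety}
If $M$ points of $V$ are $\delta$-separated by polynomials of degree at
most $d$, where $d\ge1$, then
\[
M\le D\,(C/\delta)^{2k+2}\,(d+t/k)^k .
\]
\end{lemma}

\begin{proof}
Let $\pi:\C^n\to\C^k$ be a generic linear map and write $y=\pi(z)$. On
$V$, the ratio $|z|/(1+|y|)$ is bounded. Outside an algebraic
hypersurface $Y_0\subset\C^k$, the restriction of $\pi$ to $V$ is an
unramified covering with $D$ sheets. The set
$X=V\setminus\pi^{-1}(Y_0)$ is a connected Stein manifold and is dense in
$V$. After moving the points slightly and halving the polynomials, we may
assume that the points lie in $X$ and are $\delta/3$-separated.

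Take $\Omega=dy_1\wedge\dots\wedge dy_k$ and
$\varphi_0=(k+1)\log(1+|y|^2)$. Then $\mu$ is finite, and every
$f\in\cH$ satisfies
\[
\int_X|f|^2(1+|y|)^{-2(k+1)(d+1)}d\lambda<\infty .
\]
By the definition of $t$, there are polynomials $q_1,\dots,q_D$ of degree
at most $t$ that are linearly independent on some fiber of $X$, and hence
on all nearby fibers. Define
\[
F_j(y)=\sum_{z\in X,\ \pi(z)=y}q_j(z)f(z),\qquad 1\le j\le D .
\]
These functions are holomorphic off $Y_0$. They are square integrable
against $(1+|y|)^{-2m}$, where $m=(k+1)(d+1)+t$, so they are entire.
Monomials are orthogonal for a radial weight, so each $F_j$ is a
polynomial of degree less than $m-k$.

If all $F_j$ vanish, then $f$ vanishes on an open set, and so $f=0$.
Consequently
\[
\dim\cH\le D\binom{m-1}k\le D\left(\frac{em}k\right)^k
\le De^k\left(4d+\frac tk\right)^k ,
\]
and Proposition~\ref{prop} gives the result.
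\end{proof}

\begin{lemma}\label{torus}
Let $\Delta$ be as in Theorem~\ref{newton}. If $M$ points of
$(\C\setminus\{0\})^k$ are $\delta$-separated by Laurent polynomials with
exponents in $\Delta$, then $M\le k!\vol(\Delta)(C/\delta)^{2k+2}$.
\end{lemma}

\begin{proof}
Take $X=(\C\setminus\{0\})^k$ and $\Omega=\bigwedge_jdz_j/z_j$. Write
$u_j=\log|z_j|$ and $\varphi_0=\eta\sum_j\log(2\cosh u_j)$, with $\eta>0$
to be chosen. This function is strictly plurisubharmonic and $\mu$ is
finite.

Let $h(u)=\max_{\alpha\in\Delta}\langle\alpha,u\rangle\ge0$. Each of the
given Laurent polynomials is $O(e^{h(u)})$. If
$f=\sum c_\alpha z^\alpha\in\cH$, Parseval's identity therefore gives
\begin{equation}\label{pars}
\sum_\alpha|c_\alpha|^2\int_{\R^k}
e^{2\langle\alpha,u\rangle-2(k+1)h(u)-\varphi_0(u)}\,du<\infty .
\end{equation}
All lattice points outside $(k+1)\Delta$ are at distance at least some
$\eta_0>0$ from it. For such an $\alpha$ there is a unit vector $u_0$
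with $\langle\alpha,u_0\rangle-(k+1)h(u_0)\ge\eta_0$. Choose
$\eta=\eta_0/\sqrt k$. Then the integrand in (\ref{pars}) is bounded
below on an open cone around $u_0$, so $c_\alpha=0$. Hence $\dim\cH$ is
at most the number of lattice points in $(k+1)\Delta$.

To count these, triangulate $\Delta$ by lattice simplices. Let $\sigma$
be one of them, with vertices $w_0,\dots,w_k$. If
$\alpha\in(k+1)\sigma\cap\Z^k$, then $(\alpha,k+1)$ is the sum of
\begin{itemize}
\item one of the $k!\vol(\sigma)$ lattice points in the half-open
parallelepiped spanned by the vectors $(w_j,1)$, and
\item a nonnegative integer combination of these vectors.
\end{itemize}
Given the first term, there are at most $\binom{2k+1}k\le4^k$ choices for
the second. Thus $\dim\cH\le4^kk!\vol(\Delta)$, and
Proposition~\ref{prop} applies.
\end{proof}

The next lemma is weaker in its dependence on $k$, but does not involve
$t$. It uses Lelong's inequality in projective space; see
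\cite[Chapter III]{De}. If $Y$ is an irreducible projective variety of
dimension $l$, then the Fubini--Study ball of angle $r$ about a point of
$Y$ contains at least the fraction $(\sin r)^{2l}/\deg Y$ of the volume
of $Y$.

\begin{lemma}\label{log}
If $M\ge2$ points of $V$ are $1/\sqrt2$-separated by polynomials of
degree at most $d$, then $M\le2D\,(Cd\log 2M)^k$.
\end{lemma}

\begin{proof}
Give the set $S$ of these points the uniform probability measure. Let
$H_m\subset L^2(S)$ consist of the restrictions of polynomials of degree
at most $md$, and put
\[
K_m(x)=\max\{|f(x)|^2:f\in H_m,\ \|f\|_2\le1\}.
\]
For each $x\in S$, this sequence is nondecreasing and lies in $[1,M]$. So
$K_{m+1}(x)>2K_m(x)$ for at most $\log_2M$ values of $m$. By averaging,
there is an $m<\lceil2\log_2M\rceil$ such that $K_{m+1}\le2K_m$ on a set
$S'$ of at least $M/2$ points.

Let $F=(f_1,f_2,\dots)$, with $f_1=1$, be polynomials of degree at most
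$(m+1)d$ that restrict to an orthonormal basis of $H_{m+1}$. Then
$|F(x)|^2=K_{m+1}(x)$ on $S$. For distinct $x,x'\in S'$, let $f$ attain
$K_m(x)$ and let $p$ be a given polynomial with
$|p(x)-p(x')|\ge1/\sqrt2$. The function $g=f\,(p-p(x'))/2$ belongs to
$H_{m+1}$ and satisfies
\[
\|g\|_2\le1,\qquad g(x')=0,\qquad
|g(x)|^2\ge K_m(x)/8\ge|F(x)|^2/16 .
\]
Hence the angle between the complex lines through $F(x)$ and $F(x')$ is
at least $\arcsin(1/4)>1/4$.

The projective closure of the image of $V$ under $F$ has dimension at
most $k$. By B\'ezout's inequality \cite{He}, its degree is at most
$D((m+1)d)^k$. The balls of angle $1/8$ about the images of the points of
$S'$ are disjoint, so
\[
M/2\le D\,((m+1)d)^k\,(\sin\tfrac18)^{-2k}.\qedhere
\]
\end{proof}

It remains to obtain the exponent $k$ for real points. We trade precision
for degree by composing with the Chebyshev polynomials
$T_j(\cos\theta)=\cos j\theta$. This device underlies Dubiner's metric
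\cite{Du}.

\begin{lemma}\label{cheb}
Let $0<\eps\le1$. If $a,b\in[-1,1]$ and $|a-b|>\eps$, then
$|T_j(a)-T_j(b)|\ge1/\sqrt2$ for some $1\le j<4/\eps$.
\end{lemma}

\begin{proof}
Write $a=\cos\theta$ and $b=\cos\theta'$ with $\theta,\theta'\in[0,\pi]$.
Put $\beta=|\theta-\theta'|/2$. Then
$\sin\frac{\theta+\theta'}2\ge\sin\beta>\eps/2$. Let
$J=\lceil4/\eps\rceil$ and $w_j=1-j/J$. The Fej\'er kernel
$F(x)=1+2\sum_{j=1}^{J-1}w_j\cos jx$ satisfies
$0\le F(x)\le1/(J\sin^2(x/2))$. Expanding the squares, we find
\begin{align*}
\sum_{j=1}^{J-1}w_j(\cos j\theta-\cos j\theta')^2
&=\frac J2+\frac{F(2\theta)+F(2\theta')}4
-\frac{F(\theta-\theta')+F(\theta+\theta')}2\\
&\ge\frac J2-\frac1{J\sin^2\beta}\ge\frac J4 .
\end{align*}
Since $\sum_jw_j=(J-1)/2$, one of the squares is at least $1/2$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{main} and
\ref{newton}]
A maximal subset with mutual distances greater than $\eps$ is an
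$\eps$-net. So it is enough to bound the size $M$ of a finite subset with
this property. For each pair of its points, choose a linear functional of
norm one whose values at the two points differ by more than $\eps$.

In Theorem~\ref{main}, compose these functionals with all $T_j$,
$1\le j<4/\eps$. By Lemma~\ref{cheb}, the points are
$1/\sqrt2$-separated by polynomials of degree at most
$d=\lfloor4/\eps\rfloor$. Since $2k+2\le4k$, Lemma~\ref{variety} gives
(i). For (ii), put $x=\log2M$. Lemma~\ref{log} gives
$M\le2D(Cx/\eps)^k$, so that
\[
x\le\log4D+k\log(C/\eps)+k\log x .
\]
As $k\log x\le x/2+k\log2k$, we get $x\le CL$. Substituting this into the
bound for $M$ proves (ii).

In Theorem~\ref{newton}, the functionals composed with $P$ are Laurent
polynomials with exponents in $\Delta$. The upper bound in (ii) is then
Lemma~\ref{torus} with $\delta=\eps$. For (i), compose also with the
$T_j$. The new exponents lie in $d\Delta$, because $0\in\Delta$. Now
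apply Lemma~\ref{torus} to $d\Delta$, with $\delta=1/\sqrt2$.
\end{proof}

We record some consequences. The first removes the factor $(n/k)^k$ from
Warren's bound \cite{Wa} when there is a margin. The last gives norming
sets in the sense of Calvi and Levenberg \cite{CL}. For convex bodies and
polynomials of total degree $d$, such sets of size $O(d^k)$ were
constructed by Dai and Prymak \cite{DP}.

\begin{corollary}\label{cor}
Let $0<\eps\le1$.

(i) Let $p_1,\dots,p_n$ be real polynomials of degree at most $d\ge1$ in
$k$ variables. At the points where $\eps\le|p_j|\le1$ for all $j$, they
take at most $(Cd/\eps)^k$ sign vectors.

(ii) Let $K$ be the set of real $m\times n$ matrices of rank at most $r$
with entries in $[-1,1]$, where $1\le r\le\min(m,n)$. Put $s=r(m+n-r)$.
In the entrywise maximum norm,
\[
(2\eps)^{-s}\le N(\eps,K)\le(C/\eps)^s .
\]

(iii) In any norm, the real $n_1\times\dots\times n_d$ tensors of rank at
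most $r$ and norm at most $1$ have an $\eps$-net of size at most
$(Cd/\eps)^{r(n_1+\dots+n_d)}$.

(iv) Let $\Delta$ be as in Theorem~\ref{newton}. Every nonempty compact
$K\subset(\C\setminus\{0\})^k$ has a subset $S$ of at most
$C^kk!\vol(\Delta)$ points such that $\max_K|p|\le2\max_S|p|$ for all
Laurent polynomials $p$ with exponents in $\Delta$.
\end{corollary}

\begin{proof}
Apply Lemmas~\ref{variety} and \ref{cheb} with $V=\C^k$, so that $D=1$
and $t=0$. As in the last proof, we find that the image of a polynomial
map of degree $d$ on $\R^k$ has at most $(Cd/\eps)^k$ points in the unit
ball with mutual distances greater than $\eps$. This gives (i) and (iii).

For the upper bound in (ii), choose $r$ rows that span the row space.
There are at most $2^m\le2^s$ choices. The matrix is a quadratic function
of these rows and of the coefficients that express the other rows through
them. These are $s$ variables in all.

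For the lower bound, a comparison of volumes gives at least
$(2\eps)^{-rn}$ choices for the first $r$ rows with mutual distances
greater than $2\eps$. A small perturbation makes each choice have rank
$r$. Given such a choice, each further row can be taken from at least
$(2\eps)^{-r}$ points, with mutual distances greater than $2\eps$, in the
unit ball of the row space.

For (iv), consider the $p$ with $\max_K|p|\le1$. By Lemma~\ref{torus},
there is a maximal subset $S\subset K$ that is $1/2$-separated by
finitely many of them, and it has the stated size. For every $x\in K$
there is then an $x'\in S$ with $|p(x)-p(x')|<1/2$ for all such $p$. The
claim follows by normalizing $p$.
\end{proof}

\section{Lower Bound Estimate}

We first prove Theorem~\ref{main}(iii). Let
\[
V=\{(T_1(x_1),\dots,T_D(x_1),x_2,\dots,x_k):x\in\C^k\},
\]
and use the maximum norm. This variety has degree $D$. A generic affine
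subspace of codimension $k$ meets it in $D$ points with distinct values
of $x_1$. Every function on these points is a combination of
$1,T_1(x_1),\dots,T_{D-1}(x_1)$, so $t(V)\le1$.

\begin{lemma}\label{curve}
For $\theta,\theta'\in[\pi/3,2\pi/3]$ and $\beta=|\theta-\theta'|/2$,
\[
\max_{1\le j\le D}|\cos j\theta-\cos j\theta'|
\ge\tfrac14\min(D\beta,\pi/4).
\]
\end{lemma}

\begin{proof}
Assume $\beta>0$. Put $\alpha=(\theta+\theta')/2$ and
$J=\min(D,\lfloor\pi/(2\beta)\rfloor)$. Then
$J\beta\ge\min(D\beta,\pi/4)$. Since
\[
|\sin J\alpha|+|\sin(J-1)\alpha|\ge\sin\alpha\ge\sqrt3/2,
\]
some $j$ with $J/2\le j\le J$ has $|\sin j\alpha|\ge\sqrt3/4$. As
$j\beta\le\pi/2$, we obtain
\[
|\cos j\theta-\cos j\theta'|=2|\sin j\alpha|\sin j\beta
\ge\frac{\sqrt3}{2\pi}J\beta\ge\frac{J\beta}4 .\qedhere
\]
\end{proof}

Let $\eps\le1/12$. Take $x_1=\cos\theta$, where $\theta$ runs through
$[\pi/3,2\pi/3]$ in steps of $17\eps/D$. Let each of $x_2,\dots,x_k$ run
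through $[-1,1]$ in steps of $3\eps$. This gives at least
$D(17\eps)^{-k}$ points of $V\cap B$. By Lemma~\ref{curve}, their mutual
distances exceed $2\eps$, and Theorem~\ref{main}(iii) follows.

Using the curve $(T_1,\dots,T_d)$ in every variable gives
$(d/17\eps)^k$ points. So Theorem~\ref{newton}(i) is sharp for maps of
total degree $d$, for which $k!\vol(\Delta)=d^k$.

We turn to the last assertion of Theorem~\ref{newton}. Let
$P(z)=(z^\alpha)_{\alpha\in s\Delta\cap\Z^k}$, with the maximum norm, and
restrict it to the points $z_j=e^{2\pi i\theta_j}$. There $\|P\|=1$, and
$P$ induces a translation-invariant distance on $\R^k/\Z^k$. Let $Q$ be
the convex hull of $\Delta\cup(-\Delta)$, and let $Q^\circ$ be its polar.

\begin{lemma}\label{bohr}
For large $s$, the closed ball of radius $1/2$ about $0$ in this distance
lies in the image of $(8s)^{-1}Q^\circ$.
\end{lemma}

\begin{proof}
We use the following observation, which is proved by induction on $n$. If
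$|x|\le1/4$ and $\dist(jx,\Z)\le\eta\le1/4$ for $1\le j\le n$, then
$|nx|\le\eta$.

Let $\theta$ lie in the ball. Since $|e^{2\pi ix}-1|\ge4\dist(x,\Z)$, we
have
\[
\dist(\langle\alpha,\theta\rangle,\Z)\le1/8,
\qquad\alpha\in s\Delta\cap\Z^k .
\]
For large $s$, the polytope $s\Delta$ contains a lattice translate of
$\{0,\dots,n\}^k$, with $n\ge cs$ and $c=c(\Delta)>0$. Taking differences
gives $\dist(j\theta_l,\Z)\le1/4$ for $j\le n$ and all $l$. By the
observation, $\theta$ has a representative with $|\theta_l|\le1/(4n)$ for
all $l$.

For large $s$, every vertex $v$ of $\Delta$ thus satisfies
$|\langle v,\theta\rangle|\le1/4$. The points $jv$, $1\le j\le s$, lie in
$s\Delta$. The observation now gives $s|\langle v,\theta\rangle|\le1/8$,
as required.
\end{proof}

Take a maximal subset of the torus with mutual distances greater than
$1/2$, and let $M$ be its size. The balls of radius $1/2$ about its
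points cover the torus, so by Lemma~\ref{bohr}
\begin{equation}\label{pack}
M\ge\frac{(8s)^k}{\vol(Q^\circ)} .
\end{equation}
The Blaschke--Santal\'o inequality (see \cite{Sc}) states that
$\vol(Q)\vol(Q^\circ)$ is at most the squared volume of the Euclidean
unit ball, which is at most $(2\pi)^k/k!$. Hence
\[
N(1/4,K)\ge M\ge\left(\frac8{2\pi}\right)^kk!\,s^k\vol(Q)
\ge k!\vol(s\Delta).
\]
This completes the proof of Theorem~\ref{newton}.

Finally, suppose that $\Delta$ is symmetric, so that $Q=\Delta$. Lemma
\ref{torus} gives $M\le C^kk!\,s^k\vol(\Delta)$. Comparing this with
(\ref{pack}), we obtain
\[
\vol(\Delta)\vol(\Delta^\circ)\ge C^{-k}/k!\,.
\]
By scaling and approximation the same holds for every symmetric convex
body. This is the Bourgain--Milman inequality mentioned in the
introduction.

\begin{thebibliography}{99}

\bibitem{Bl} Z. B{\l}ocki, A lower bound for the Bergman kernel and the
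Bourgain--Milman inequality, in \emph{Geometric Aspects of Functional
Analysis}, Lecture Notes in Math. 2116, Springer, 2014, 53--63.

\bibitem{BM} J. Bourgain and V. D. Milman, New volume ratio properties
for convex symmetric bodies in $\R^n$, \emph{Invent. Math.} 88 (1987),
319--340.

\bibitem{CL} J.-P. Calvi and N. Levenberg, Uniform approximation by
discrete least squares polynomials, \emph{J. Approx. Theory} 152 (2008),
82--100.

\bibitem{DP} F. Dai and A. Prymak, Optimal polynomial meshes exist on any
multivariate convex domain, \emph{Found. Comput. Math.} 24 (2024).

\bibitem{De} J.-P. Demailly, \emph{Complex Analytic and Differential
Geometry}, Institut Fourier, Grenoble, 2012.

\bibitem{Du} M. Dubiner, The theory of multi-dimensional polynomial
approximation, \emph{J. Anal. Math.} 67 (1995), 39--116.

\bibitem{Ha} J. Harris, A bound on the geometric genus of projective
varieties, \emph{Ann. Scuola Norm. Sup. Pisa} (4) 8 (1981), 35--68.

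\bibitem{He} J. Heintz, Definability and fast quantifier elimination in
algebraically closed fields, \emph{Theoret. Comput. Sci.} 24 (1983),
239--277.

\bibitem{Ho} L. H\"ormander, $L^2$ estimates and existence theorems for
the $\dbar$ operator, \emph{Acta Math.} 113 (1965), 89--152.

\bibitem{Ko} A. G. Kouchnirenko, Poly\`edres de Newton et nombres de
Milnor, \emph{Invent. Math.} 32 (1976), 1--31.

\bibitem{La} H. J. Landau, Necessary density conditions for sampling and
interpolation of certain entire functions, \emph{Acta Math.} 117 (1967),
37--52.

\bibitem{Na} F. Nazarov, The H\"ormander proof of the Bourgain--Milman
theorem, in \emph{Geometric Aspects of Functional Analysis}, Lecture
Notes in Math. 2050, Springer, 2012, 335--343.

\bibitem{Sc} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski
Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Wa} H. E. Warren, Lower bounds for approximation by nonlinear
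manifolds, \emph{Trans. Amer. Math. Soc.} 133 (1968), 167--178.

\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame Geometry with Application
in Smooth Analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\bibitem{ZK} Y. Zhang and J. Kileel, Covering number of real algebraic
varieties and beyond: improved bounds and applications, arXiv:2311.05116.

\end{thebibliography}

\end{document}
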